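# Universality of the spectral radius of i.i.d. matrices under a sharp tail condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral radius of a large matrix with i.i.d. centred entries of unit variance has Gumbel fluctuations, and that its extremal eigenvalues form a Poisson process, whenever the entry distribution satisfies $\mathbf P(|\chi|>s)=o(s^{-8/3}(\log s)^{-2/3})$. The entries may be real, or complex with any value of $\mathbf E\chi^2$. The statement is false if $o$ is replaced by $O$. Universality was previously known for complex entries with $\mathbf E\chi^2=0$ and finite moments of high order.

*Keywords:* spectral radius, Gumbel distribution, heavy tails, Lindeberg method.

## 1. Introduction

### 1.1. The main result

Let $X=n^{-1/2}(\chi_{ab})_{a,b=1}^n$, where the $\chi_{ab}$ are independent copies of a centred random variable $\chi$ with $\mathbf E|\chi|^2=1$. Put
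$$\gamma=\log n-2\log\log n-\log 2\pi,\qquad r(x)=1+\sqrt{\frac{\gamma}{4n}}+\frac{x}{\sqrt{4n\gamma}}.$$
We show that the spectral radius $\rho(X)$ satisfies
$$\mathbf P\big(\rho(X)\le r(x)\big)\to\exp\big(-\tfrac\beta2 e^{-x}\big),\tag{1.1}$$
with $\beta=1$ in the real case and $\beta=2$ in the complex case. The only further hypothesis is that
$$h(s):=s^{8/3}(\log s)^{2/3}\,\mathbf P(|\chi|>s)\to0\qquad(s\to\infty).\tag{1.2}$$
We also show that (1.1) fails whenever $h$ is bounded but does not tend to zero. In particular, a finite $p$-th moment guarantees the Gumbel law if and only if $p>8/3$.

### 1.2. Related universality results

For Ginibre matrices, (1.1) is due to Rider [R] in the complex case and to Rider and Sinclair [RS] in the real case. Its universality was conjectured by Bordenave and Chafaï [BC].

After the estimates of [AEK, CEX1], Cipolloni, Erdős and Xu [CEX2] proved the conjecture, together with the Poisson limit, for complex entries with $\mathbf E\chi^2=0$ and all moments finite. They remark that moments up to some unspecified order would suffice, and they leave the real case open. To our knowledge, theirs is the strongest earlier result; see [H] for a recent account.

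The convergence $\rho(X)\to1$ requires only a finite variance [BCG]. For Wigner matrices, Lee and Yin [LY] showed that the Tracy–Widom law holds exactly when $s^4\mathbf P(|\chi|>s)\to0$. Condition (1.2) plays the corresponding role here.

### 1.3. New ingredients

The threshold has a simple heuristic explanation. Adding $t$ to the entry $(a,b)$ multiplies $\det(z-X)$ by $1-tG_{ba}(z)$, where $G(z)=(z-X)^{-1}$. For $a\neq b$, the maximum of $|G_{ba}|$ on $|z|=r(x)$ is of order $(\gamma/n)^{1/4}$. A single entry therefore matters once $|\chi_{ab}|$ reaches $n^{3/4}\gamma^{-1/4}$, and (1.2) says that no entry is this large.

The proof uses neither Hermitization, nor local laws, nor Dyson Brownian motion. It has three parts.

*A norm that controls its own variation.* Eigenvalue counts are locally constant as long as $G$ stays bounded on the boundaries of the counting regions. We multiply them by a cutoff in the entrywise $\ell^3$ norm of $G$. The Lindeberg error for this product is bounded by the same norm, so a priori estimates are needed only for Gaussian matrices. The replacement method for random matrices goes back to [Ch, TV]; we use the Bernoulli interpolation of [KY].

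*Removing $\mathbf E\chi^2$.* Two Gaussian integrations by parts show that $\mathbf E\chi^2$ has no effect away from the real axis. This step is in the spirit of the unmatched-index expansions of [CEX1].

*A solvable model for the largest entries.* As in [LY], we condition on the largest entries. We then convert them into spikes of the covariance of a Gaussian matrix. The complex spiked model is solved with an extension of Kostlan's identity [K], closely related to [KK]. Near the real axis we use the partial Schur decomposition of [EKS, E] and the orthogonality of minors, as in [BCG].

### Conventions and notations

We set $\delta=\sqrt{\gamma/n}$ and $\alpha=n^{-1/20}$. The number $\kappa>0$ is a sufficiently small absolute constant, and $\epsilon>0$ is arbitrarily small compared with $\kappa$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Ginibre matrices $\mathsf G$ have entries of variance $1/n$. The resolvent $G(z)=(z-Y)^{-1}$ always refers to the matrix $Y$ under discussion.

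"W.h.p." means with probability tending to one, and "w.o.p." means with probability $1-O(n^{-D})$ for every $D$. We write $\xi\prec\zeta$ if $\xi\le n^\epsilon\zeta$ w.h.p. for every $\epsilon>0$.

Let $H$ be deterministic, and let $u,v$ be independent Gaussian vectors with entries of variance at most $1/n$, or a uniformly distributed orthonormal pair. We often use the standard w.o.p. bounds
$$\|Hu\|\le n^{-1/2+\epsilon}\|H\|_2,\qquad |v^THu|\le n^{-1+\epsilon}\|H\|_2.\tag{1.3}$$
If $u,v$ are independent, and each is isotropic Gaussian of variance $\asymp 1/n$ or uniform on the sphere, the reverse inequalities hold w.h.p. with $-\epsilon$ in place of $\epsilon$.

## 2. Main results

If $|\mathbf E\chi^2|=1$, then $\chi$ is a unimodular multiple of a real variable. We then take $\chi$ real and set $\beta=1$. Otherwise $\beta=2$.

Write the eigenvalues of $X$ as $r(x_j)e^{i\theta_j}$. When $\beta=1$, keep only those in the closed upper half-plane, so that $\theta_j\in[0,\beta\pi]$ in both cases. Label them so that $x_1\ge x_2\ge\cdots$.

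**Theorem 2.1 (Poisson and Gumbel limits).** *Assume (1.2). Take finitely many disjoint rectangles $(x,x']\times J$, where $-\infty<x<x'\le\infty$ and $J\subset[0,\beta\pi]$ is an interval. The numbers of points $(x_j,\theta_j)$ in these rectangles converge jointly to independent Poisson variables with means $(e^{-x}-e^{-x'})|J|/2\pi$. In particular,*
$$\mathbf P\big(\rho(X)\le r(x),\ \theta_1\le\theta\big)\to\frac{\theta}{\beta\pi}\exp\big(-\tfrac\beta2e^{-x}\big),\qquad 0\le\theta\le\beta\pi.$$
*If $\beta=1$, then w.h.p. no real eigenvalue has modulus larger than $r(x)$.*

**Theorem 2.2 (Sharpness).** *If $0<\limsup_{s\to\infty}h(s)<\infty$, then for all sufficiently negative $x$,*
$$\limsup_{n\to\infty}\mathbf P\big(\rho(X)\le r(x)\big)>\exp\big(-\tfrac\beta2e^{-x}\big).$$

**Corollary 2.3 (Optimal moment condition).** *For either value of $\beta$, the condition $\mathbf E|\chi|^{8/3}\log^a(2+|\chi|)<\infty$ implies (1.1) if and only if $a\ge2/3$.*

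**Remark 2.4.** Condition (1.2) is thus necessary and sufficient among laws with bounded $h$. We expect (1.1) to fail also for every law with unbounded $h$, but we do not prove this. We do not treat the rightmost eigenvalue or the convergence of moments, which are also studied in [CEX2].

## 3. Main technical results

Fix $x_0\in\mathbb R$. A *grid* is a deterministic compact set $\Gamma\subset\{r(x_0)\le|z|\le3\}$, possibly depending on $n$, that is covered by a bounded number of circles centred at $0$ and rays from $0$. A *count function* $F(Y)$ is a $[0,1]$-valued function of the numbers of eigenvalues of $Y$ in the components of $\mathbb C\setminus\Gamma$.

Let $\Gamma_0\subset\Gamma$ be an $n^{-3}$-net with $|\Gamma_0|\le Cn^3$. If $\|G\|\le n$ on $\Gamma_0$, then no eigenvalue lies on $\Gamma$, and $F$ is constant near $Y$. All resolvent bounds below extend from $\Gamma_0$ to $\Gamma$ by the resolvent identity.

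### 3.1. Gaussian matrices with a spiked covariance

Call a Hermitian matrix $\Sigma=1+\Delta$ *admissible* if
$$\Delta\ge-n^{-1/3},\qquad \delta\|\Delta\|_2\le\tfrac1{100},\qquad \delta|\operatorname{Tr}\Delta|\le C.$$
For such $\Sigma$ set $\mathfrak a_n=\det(1-\delta\Delta)^{-1}$, so that
$$0\le\log\mathfrak a_n-\delta\operatorname{Tr}\Delta\le\delta^2\|\Delta\|_2^2.\tag{3.1}$$

**Proposition 3.1.** *Let $\mathsf G$ be complex Ginibre and $\Sigma$ admissible.*

(i) *If $\mathfrak a_n\to\mathfrak a$, then $\mathsf G\Sigma^{1/2}$ has the Poisson limit of Theorem 2.1 with $\beta=2$ and all means multiplied by $\mathfrak a$.*

(ii) *On every grid, $\sup_\Gamma\|G\|_2\prec n^{3/4}$.*

For real matrices we need only the regions
$$\mathcal A=\{|z|\ge r(x_0-1),\ |\operatorname{Im}z|\le2\alpha|z|\}\cup\{|z|\ge\tfrac32\},$$
$$\mathcal A'=\{r(x_0)\le|z|\le3,\ |\operatorname{Im}z|\le\alpha|z|\}\cup\{\tfrac74\le|z|\le3\}.$$

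**Proposition 3.2.** *Let $\mathsf G$ be real Ginibre and $\Sigma$ real and admissible. Then w.h.p. $\mathsf G\Sigma^{1/2}$ has no eigenvalue in $\mathcal A$, and $\sup_{\mathcal A'}\|G\|_2\prec n^{3/4}$.*

### 3.2. Comparison theorems

In this subsection $\Gamma\subset\{|z|\le2\}$ is a grid and $F$ is any count function. Let
$$T=\sum_{i=1}^Kt_ie_{a_i}e_{b_i}^T,\qquad K\le n^{3\kappa},\quad |t_i|\le n^{1/4},$$
be deterministic. The $2K$ indices $a_i,b_i$ are distinct and form a set $\mathcal S$; put $m=n-2K$. Let $|\tau|\le\sigma^2\le1$, and assume that
$$\Sigma=\sigma^2+\sum_i|t_i|^2e_{b_i}e_{b_i}^T\tag{3.2}$$
is admissible. Define $Y^\tau=T+(y_{ab})$, where the $y_{ab}$ are i.i.d. centred Gaussians with $\mathbf E|y_{ab}|^2=\sigma^2/n$ and $\mathbf Ey_{ab}^2=\tau/n$.

Let $\Omega$ be the diagonal matrix equal to $n^{1/5}$ on $\mathcal S$ and to $1$ elsewhere. A random matrix is *regular on $\Gamma$* if $\sup_\Gamma\|\Omega G\Omega\|_2\prec n^{3/4}$.

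**Proposition 3.3 (From spikes to entries).** *Suppose that either $\tau=0$ and $\mathsf G$ is complex, or $\tau=\sigma^2$, both $T$ and $\mathsf G$ are real, and $\Gamma\subset\mathcal A'$. Then $Y^\tau$ is regular on $\Gamma$, and $\mathbf EF(Y^\tau)-\mathbf EF(\mathsf G\Sigma^{1/2})\to0$.*

**Proposition 3.4 (Changing the pseudo-variance).** *Suppose that $|zz'-s\tau|\ge c\alpha$ for all $z,z'\in\Gamma$ and $s\in[0,1]$. If $Y^0$ is regular on $\Gamma$, then so is $Y^\tau$, and $\mathbf EF(Y^\tau)-\mathbf EF(Y^0)\to0$.*

**Proposition 3.5 (Lindeberg comparison).** *Let $X'$ have entries $t_i$ at $(a_i,b_i)$ and i.i.d. entries distributed as $n^{-1/2}\chi'$ elsewhere. Put $\mu=\mathbf E\chi'$ and suppose that*
$$|\mu|\le n^{-5/4+2\kappa},\quad \mathbf E|\chi'-\mu|^2=\sigma^2,\quad \mathbf E(\chi'-\mu)^2=\tau,\quad \mathbf E|\chi'-\mu|^3\le Cn^{1/4-\kappa/3}.$$
*If $Y^\tau$ is regular on $\Gamma$, then $\mathbf EF(X')-\mathbf EF(Y^\tau)\to0$.*

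## 4. Proofs of Theorems 2.1 and 2.2 and Corollary 2.3

**Lemma 4.1.** *Let $X'$ be as in Proposition 3.5, with $\mathfrak a_n\to\mathfrak a$. Suppose that either $\limsup|\tau|<1$ (set $\beta=2$) or $X'$ is real (set $\beta=1$). Then the Poisson limit of Theorem 2.1 holds for $X'$, with means multiplied by $\mathfrak a$. So does the assertion about real eigenvalues.*

*Proof.* Let $\Gamma$ consist of the circles that bound the given rectangles, the circle $|z|=2$, and radial segments at the angular endpoints joining the innermost circle to the outermost. For $\beta=2$, Propositions 3.3, 3.4 and 3.5 carry the limit of Proposition 3.1 along the chain
$$\mathsf G\Sigma^{1/2}\ \to\ Y^0\ \to\ Y^\tau\ \to\ X'.$$

For $\beta=1$ we have $\tau=\sigma^2$. Place the segments at the angles $\pm\theta$, where $\theta$ runs over $\alpha$, $\pi-\alpha$ and the angular endpoints in $(0,\pi)$. The grid $\Gamma^+=\Gamma\cap\{\alpha\le\arg z\le\pi-\alpha\}$ satisfies the hypothesis of Proposition 3.4. The first two arrows, starting from complex $\mathsf G$, show that $Y^\tau$ is regular on $\Gamma^+$ and has the required Poisson counts in its cells. Since $Y^\tau$ is real, it is also regular on the reflection of $\Gamma^+$.

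Now apply Proposition 3.2 and the real case of Proposition 3.3 to $\Gamma\cap\mathcal A'$. They show that $Y^\tau$ is regular there, and that w.h.p. the cells along the real axis and the region $|z|>2$ contain no eigenvalue. Hence $Y^\tau$ is regular on all of $\Gamma$, and Proposition 3.5 applies. ∎

### 4.1. Conditioning on the large entries

Assume that $h$ is bounded. Set
$$s_n=n^{3/4-\kappa},\qquad s_*=(n/\delta)^{1/2}=n^{3/4}\gamma^{-1/4},\qquad H_n=\sup_{s\ge s_n}h(s).$$
Then
$$n^2\,\mathbf P(|\chi|>us_*)\le CH_nu^{-8/3}\qquad\text{whenever }us_*\ge s_n.\tag{4.1}$$

Let $T$ collect the entries of $X$ with $|\chi_{ab}|>s_n$. Each entry belongs to $T$ with probability $p_n\le Cn^{-2+8\kappa/3}$. So w.h.p. $K\le n^{3\kappa}$, and the $2K$ indices are distinct, because $np_n+n^3p_n^2\to0$.

Given $T$, the other entries are i.i.d. with the law of $n^{-1/2}\chi'$, where $\chi'$ is $\chi$ conditioned on $|\chi|\le s_n$. Integrating the tail bound gives
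$$|\mu|\le Cs_n^{-5/3},\qquad \mathbf E|\chi'-\mu|^3\le Cs_n^{1/3},\qquad \tau\to\mathbf E\chi^2,$$
$$0\le1-\sigma^2=\mathbf E[|\chi|^2;|\chi|>s_n]+O(p_n)\le Cs_n^{-2/3}.$$
Thus $\chi'$ satisfies the hypotheses of Proposition 3.5.

Put $\xi_{ab}=s_*^{-2}|\chi_{ab}|^2\mathbf 1_{|\chi_{ab}|>s_n}$. For the matrix (3.2),
$$\delta\operatorname{Tr}\Delta=\sum_{a,b}(\xi_{ab}-\mathbf E\xi_{ab})+o(1),\qquad \delta^2\|\Delta\|_2^2\le2\sum_{a,b}\xi_{ab}^2+o(1).$$
Fix $0<u\le1$ and let $\mathcal E_u=\{\max|\chi_{ab}|\le us_*\}$. By (4.1), $\mathbf P(\mathcal E_u)\ge\exp(-CH_nu^{-8/3})$. On $\mathcal E_u$ we have $|t_i|\le n^{1/4}$. Conditionally on $\mathcal E_u$ the entries remain i.i.d., and (4.1) yields
$$\mathbf E[\delta\operatorname{Tr}\Delta\mid\mathcal E_u]=-b_n+o(1),\qquad b_n:=n^2\,\mathbf E[\xi_{11};|\chi_{11}|>us_*]\le CH_nu^{-2/3},\tag{4.2}$$
$$\operatorname{Var}(\delta\operatorname{Tr}\Delta\mid\mathcal E_u)+\mathbf E[\delta^2\|\Delta\|_2^2\mid\mathcal E_u]\le CH_nu^{4/3}+o(1).\tag{4.3}$$
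Lemma 4.1 applies along any subsequence of admissible realizations of $T$ on which $\mathfrak a_n$ converges. Therefore, uniformly over such realizations, the conditional law of the counts differs by $o(1)$ from the Poisson law with factor $\mathfrak a_n$.

### 4.2. Conclusion

*Proof of Theorem 2.1.* Here $H_n\to0$. Take $u=1$. Then $\mathcal E_1$ holds w.h.p. By (4.2), (4.3) and (3.1), $\Sigma$ is admissible w.h.p. and $\mathfrak a_n\to1$ in probability. ∎

*Proof of Theorem 2.2.* Since $s_*(n+1)/s_*(n)\to1$, there are $b>0$ and a subsequence along which $n^2\mathbf P(|\chi|>s_*)\ge b$. Along it, $b_n\ge b$ for every $u\le1$.

Fix $u$ small enough in terms of $b$ and $\sup h$. By (4.2), (4.3) and (3.1), with conditional probability at least $1/2$ given $\mathcal E_u$, the matrix $\Sigma$ is admissible and $\mathfrak a_n\le e^{-b/2}$. Hence, for some $c>0$ independent of $x$,
$$\limsup_{n\to\infty}\mathbf P(\rho(X)\le r(x))\ge c\exp\big(-\tfrac\beta2e^{-b/2}e^{-x}\big).$$
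This exceeds $\exp(-\frac\beta2e^{-x})$ when $x$ is sufficiently negative. ∎

*Proof of Corollary 2.3.* For $a\ge2/3$, the moment condition implies (1.2) by dominated convergence.

For $a<2/3$, let $|\chi|$ take the value $s=\exp(2^k)$ with probability $s^{-8/3}(\log s)^{-2/3}$ for each large $k$. Put the remaining mass at a single point, chosen so that $\mathbf E|\chi|^2=1$. Give $\chi$ an independent uniform sign or phase. The moment is finite and $\limsup h=1$, so Theorem 2.2 applies. ∎

## 5. Proof of the Lindeberg comparison: Proposition 3.5

Fix an even integer $q\ge4/\epsilon$, so that $|\Gamma_0|^{1/q}\le n^\epsilon$. Fix a smooth $\phi:\mathbb R\to[0,1]$ with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$. Define
$$g_{cd}=\Big(\sum_{z\in\Gamma_0}|G_{cd}(z)|^q\Big)^{1/q},\qquad \Lambda=n^{5/12+5\epsilon},\qquad \Psi=\Lambda^{-3}\sum_{c,d}g_{cd}^3,\qquad \Phi=F\phi(\Psi).$$
We set $\Psi=\infty$ if an eigenvalue lies in $\Gamma_0$. If $\Psi\le C$, then $\|G\|\le Cn^{1/3}\Lambda\le n$ on $\Gamma_0$.

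**Step 1: Changing one entry.** Let
$$\omega_{ab}=g_{ba}+\Lambda^{-1}\Big(\sum_cg_{ca}^3\Big)^{1/3}\Big(\sum_dg_{bd}^3\Big)^{1/3}.$$
The key observation is that
$$\sum_{a,b}\omega_{ab}^3\le4(\Psi+\Psi^2)\Lambda^3.\tag{5.1}$$

Let $\Psi(Z)\le3$ and $Z_t=Z+te_ae_b^T$. The resolvent of $Z_t$ is
$$G+\frac{t}{1-tG_{ba}}\,Ge_ae_b^TG.$$
Its $a$-th column and $b$-th row are those of $G$ divided by $1-tG_{ba}$. So, writing $\omega_{ab}=\omega_{ab}(Z)$, for $|t|\omega_{ab}\le1/2$ we have
$$F(Z_t)=F(Z),\qquad |\Psi(Z_t)^{1/3}-\Psi(Z)^{1/3}|\le2|t|\omega_{ab},\qquad \omega_{ab}(Z_t)\asymp\omega_{ab}.\tag{5.2}$$

By Hölder's inequality, the function $f\mapsto\|f\|_{\ell^q}^3$ is $C^2$, and away from $0$ its $j$-th derivative has norm at most $C_q\|f\|_{\ell^q}^{3-j}$ for $j\le3$. In the norm $\Psi^{1/3}$, the $j$-th derivative in $t$ of the resolvent is $O(\omega_{ab}^j)$ in the above range. Hence
$$|\Phi(Z_t)-P(t)|\le C|t|^3\omega_{ab}^3,\tag{5.3}$$
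where $P$ is a quadratic polynomial in $t,\bar t$ whose coefficients of degree $j$ are $O(\omega_{ab}^j)$. Since $0\le\Phi\le1$, the bound (5.3) also holds for $|t|\omega_{ab}>1/2$.

**Step 2: The Gaussian input.** W.h.p. $Y^\tau$ satisfies $\|\Omega G\Omega\|_2\le n^{3/4+\epsilon}$ on $\Gamma$. Its law is invariant under conjugation by orthogonal matrices acting on $\mathcal S^c$. By (1.3), w.h.p. for all $z\in\Gamma_0$,
$$|G_{cd}|\le\begin{cases}n^{-1/4+3\epsilon}&c\ne d,\text{ both outside }\mathcal S,\\ n^{1/20+2\epsilon}&\text{exactly one of }c,d\text{ in }\mathcal S,\\ n^{7/20+\epsilon}&c,d\in\mathcal S.\end{cases}\tag{5.4}$$

We also have $|G_{cc}|\le2$ for $c\notin\mathcal S$. Indeed, suppose $|G_{cc}|\ge1$. The resolvent of the minor without index $c$ has entries $G^{(c)}_{kl}=G_{kl}-G_{kc}G_{cl}/G_{cc}$, so $\|G^{(c)}\|_2\le2n^{3/4+\epsilon}$. The Schur complement formula and (1.3) then give $1/G_{cc}=z-y_{cc}-y_{c\cdot}G^{(c)}y_{\cdot c}=z+o(1)$.

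Summing the cubes of these bounds gives $\Psi(Y^\tau)=o(1)$ w.h.p.

Let $\mathbf 1$ be the all-ones vector. The same invariance bounds every entry of $G\mathbf 1$ and $\mathbf 1^TG$ by $n^{3/5}$. Since $|\mu|n^{-1/2}|\mathbf 1^TG\mathbf 1|=o(1)$, continuously adding $\mu n^{-1/2}\mathbf 1\mathbf 1^T$ changes each resolvent entry by $O(n^{-11/20+2\kappa})$ and preserves $F$.

Next reset the $K$ entries $(a_i,b_i)$ to $t_i$. Each change is at most $n^{-0.49}$ w.h.p., and $Kn^{-0.49}\Lambda=o(1)$. By (5.1) and (5.2), the resulting Gaussian matrix $Y'$ satisfies $\Psi(Y')\le1$ and $F(Y')=F(Y^\tau)$ w.h.p. Its entries have the same means and real covariance matrices as those of $X'$.

**Step 3: Interpolation.** Let $x_{ab}$ and $y_{ab}$ be the centred entries of $X'$ and $Y'$. Form $Z^s$ by taking each entry, independently, from $X'$ with probability $s$ and from $Y'$ otherwise. Let $Z^{ab}$ be $Z^s$ with its $(a,b)$ entry replaced by its mean. Then
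$$\frac{d}{ds}\mathbf E\Phi(Z^s)=\sum_{a,b}\mathbf E\big[\Phi(Z^{ab}+x_{ab}e_ae_b^T)-\Phi(Z^{ab}+y_{ab}e_ae_b^T)\big].$$

On $\{\Psi(Z^{ab})\le3\}$ we use (5.3), and the polynomial terms cancel. On the complement, the first term is nonnegative. The second vanishes when $|y_{ab}|\le n^{-0.49}$: otherwise (5.2), applied at $Z^{ab}+y_{ab}e_ae_b^T$, would give $\Psi(Z^{ab})\le2+o(1)$. Therefore
$$\frac{d}{ds}\mathbf E\Phi(Z^s)\ge-Cn^{-5/4-\kappa/3}\sum_{a,b}\mathbf E\big[\omega_{ab}(Z^{ab})^3;\ \Psi(Z^{ab})\le3\big]-o(1).$$

With probability at least $1/2$, independently of $Z^{ab}$, the centred $(a,b)$ entry of $Z^s$ has modulus at most $n^{-0.49}$. By (5.2) and (5.1), the last sum is thus at most
$$C\,\mathbf E\Big[\sum_{a,b}\omega_{ab}(Z^s)^3;\ \Psi(Z^s)\le4\Big]\le C\Lambda^3=Cn^{5/4+15\epsilon}.$$
For $\epsilon<\kappa/50$ we obtain
$$\mathbf EF(X')\ge\mathbf E\Phi(X')\ge\mathbf E\Phi(Y')-o(1)=\mathbf EF(Y^\tau)-o(1).$$
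The same inequality for $1-F$ completes the proof. ∎

## 6. Changing the pseudo-variance: Proof of Proposition 3.4

Keep $q$ and $\phi$ from Section 5, but now put
$$L=n^{3/4+\epsilon},\qquad \Psi=\sum_{z\in\Gamma_0}\big(\|\Omega G(z)\Omega\|_2/L\big)^{2q},\qquad \Phi=F\phi(\Psi).$$
The function $\Phi$ is smooth with bounded derivatives, and $\Psi(Y^0)\le1$ w.h.p. It suffices to show that $\mathbf E\Phi(Y^\tau)-\mathbf E\Phi(Y^0)\to0$. The choice $F=1$ then gives regularity, and general $F$ gives the comparison.

Let $\partial_{ab}$ be the holomorphic derivative in the entry $(a,b)$, so that $\partial_{ab}G_{cd}=G_{ca}G_{bd}$. Gaussian interpolation gives
$$\frac d{ds}\mathbf E\Phi(Y^{s\tau})=\frac1n\operatorname{Re}\Big(\tau\sum_{a,b}\mathbf E\,\partial_{ab}^2\Phi\Big).\tag{6.1}$$

**Step 1: Power counting.** A *network of degree $d$* is an expression
$$\mathcal N=L^{d-\ell}F\phi^{(j)}(\Psi)\sum_{z_1,\dots,z_k\in\Gamma_0}c(z_1,\dots,z_k)\sum_{\text{indices}}(\text{weights})\times(\text{product of }\ell\text{ factors}),$$
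with $c$ bounded and deterministic, subject to three rules.

- Each factor is an entry of some $G(z_p)$ or of its complex conjugate, and each $z_p$ occurs in at least $2q$ factors.
- Each index occurs in exactly two factors, either twice as a row index or twice as a column index.
- An index with value $i$ carries a deterministic weight of modulus at most $\Omega_{ii}^2$.

The sum over indices is a product of traces of even length. A trace of two or more matrices is bounded by the product of their Hilbert–Schmidt norms. Since $\Psi\le2$ on the support of $\phi^{(j)}(\Psi)$, we get $|\mathcal N|\le CL^d$.

Call an index *marked* if its weight is identically $1$ and neither of its two factors is conjugated. The chain rule expresses $\sum_{a,b}\partial_{ab}^2\Phi$ as a sum of three networks of degree $2$. In each of them, $a$ and $b$ are marked and lie in a trace of length $4$ or $6$.

**Step 2: Expanding a marked index.** Consider a marked column index $a$ in $G_{ca}G'_{c'a}$, where $G=G(z)$ and $G'=G(z')$. Row indices are treated symmetrically. For $a\notin\mathcal S$ we have $zG_{ca}=\mathbf 1_{c=a}+\sum_iG_{ci}y_{ia}$. Therefore
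$$zz'\sum_aG_{ca}G'_{c'a}=zz'\sum_{a\in\mathcal S}G_{ca}G'_{c'a}+\sum_{a\notin\mathcal S}\sum_{i,j}G_{ci}G'_{c'j}\,y_{ia}y_{ja}+R,$$
$$R=\sum_{a\notin\mathcal S}\big(z'\mathbf 1_{c=a}G'_{c'a}+zG_{ca}\mathbf 1_{c'=a}-\mathbf 1_{c=a}\mathbf 1_{c'=a}\big).$$
With $\mathcal D=s\tau\partial+\sigma^2\bar\partial$, two integrations by parts give
$$\mathbf E[y_{ia}y_{ja}f]=\frac{s\tau}n\mathbf 1_{i=j}\,\mathbf Ef+\frac1{n^2}\mathbf E\,\mathcal D_{ia}\mathcal D_{ja}f.$$
The first term reproduces the original sum with coefficient $s\tau m/n$. Move it to the left and divide by $zz'-s\tau m/n$, which has modulus at least $c\alpha$. For a network $\mathcal N$ of degree $d$, this gives
$$\mathbf E\mathcal N=\alpha^{-1}\Big(n^{-2/5}\,\mathbf E\mathcal N_1+n^{-2}\sum\mathbf E\mathcal N_2+\mathbf E\mathcal R\Big).\tag{6.2}$$

Here $\mathcal N_1$ has degree $d$. It comes from $a\in\mathcal S$, where $1=n^{-2/5}\Omega_{aa}^2$.

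The $\mathcal N_2$ are boundedly many networks of degree $d+2$. Indeed, each derivative raises the degree by one. The operator $\mathcal D_{ia}$ creates $i$ as a column index and $a$ as a row index, so the pairing rule is preserved. Every other marked index remains marked in $\mathcal N_1$ and $\mathcal N_2$.

In $\mathcal R$, one or two factors are replaced by entries of the identity. By Hölder's inequality, the sums over the $z_p$ then cost at most $Cn^\epsilon$. If the trace containing $a$ has length at least $4$, at least two factors remain in it, and $|\mathcal R|\le Cn^\epsilon L^{d-1}$. For length $2$ we use $\sum_a|G_{aa}|\le\sqrt n\|G\|_2$ and get $|\mathcal R|\le Cn^{1/2+\epsilon}L^{d-1}$.

**Step 3: Conclusion.** Apply (6.2) to the index $a$, and then to the index $b$ in the resulting $\mathcal N_1$ and $\mathcal N_2$. We have $n^{-2}L^2\le n^{-2/5}$ and $n^{1/2}/L\le n^{-1/4}$. So (6.1) is bounded by
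$$Cn^{-1+\epsilon}L^2\big(\alpha^{-1}n^{-3/4}+\alpha^{-2}n^{-2/5-1/4}\big)\le Cn^{-1/20+3\epsilon}.\qquad∎$$

## 7. From spikes to entries: Proof of Proposition 3.3

In this section $\lesssim$ hides factors $n^{C\kappa}$. All bounds hold w.h.p., simultaneously on $\Gamma_0$. Let $P$ and $P_b$ be the coordinate projections onto $\mathcal S$ and $\{b_1,\dots,b_K\}$.

**Step 1: Coupling.** In law, $\mathsf G\Sigma^{1/2}=\sigma\mathsf G+\sum_it_iu_ie_{b_i}^T$, where the $u_i$ are independent Gaussian vectors with entries of variance $1/n$. Choose a unitary matrix $O$, orthogonal in the real case, that depends only on the $u_i$. It fixes every $e_{b_i}$ and sends the $e_{a_i}$ to the Gram–Schmidt orthonormalization of the $(1-P_b)u_i$.

Then $O^*u_i-e_{a_i}$ is supported in $\mathcal S$ and has norm $\lesssim n^{-1/2}$. Conjugation by $O$ therefore produces a matrix
$$\widetilde Y=Y^\tau+E,\qquad E=PEP_b,\qquad \|E\|\lesssim n^{-1/4}.$$

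Write matrices in blocks, with $1$ for $\mathcal S$ and $2$ for $\mathcal S^c$. Let $\widetilde G$ be the resolvent of $\widetilde Y$, and let $G_0$ be the resolvent of its block $Y_{22}$. This block is an $m\times m$ Ginibre matrix multiplied by $\sigma\sqrt{m/n}\in[1-o(1),1]$. Proposition 3.1 or 3.2 gives $\|\widetilde G\|_2+\|G_0\|_2\prec n^{3/4}$.

**Step 2: The rows and columns in $\mathcal S$.** We have
$$\widetilde G_{22}-G_0=G_0Y_{21}\widetilde G_{11}Y_{12}G_0.$$
The column space of this matrix lies in a space of dimension at most $2K$ that is independent of $Y_{12}$. Its row space lies in such a space independent of $Y_{21}$. Apply (1.3) to $G_0$ and to the projections onto these two spaces. This gives
$$\|Y_{12}\widetilde G_{22}\|_2+\|\widetilde G_{22}Y_{21}\|_2\lesssim n^{1/4},\qquad \|Y_{12}\widetilde G_{22}Y_{21}\|_2\lesssim n^{-1/4}.$$

Let $M=(z-\widetilde Y_{11})^{-1}$. Since $T^2=ET=P_bT=0$, we have $(z-T)^{-1}=z^{-1}+z^{-2}T$ and $\|(\widetilde Y_{11}-T)(z-T)^{-1}\|\lesssim n^{-1/4}$. Hence $\|M\|\lesssim n^{1/4}$ and $\|P_bM\|\le C$. The identities
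$$\widetilde G_{11}=M+MY_{12}\widetilde G_{22}Y_{21}M,\qquad \widetilde G_{12}=MY_{12}\widetilde G_{22},\qquad \widetilde G_{21}=\widetilde G_{22}Y_{21}M$$
now yield
$$\|\widetilde G_{11}\|_2+\|P_b\widetilde G_{12}\|_2\lesssim n^{1/4},\qquad \|\widetilde G_{12}\|_2+\|\widetilde G_{21}\|_2\lesssim n^{1/2},\qquad \|P_b\widetilde G_{11}\|_2\lesssim1.$$
For small $\kappa$, it follows that $\|\Omega\widetilde G\Omega\|_2\prec n^{3/4}$.

**Step 3: Removing $E$.** We have $\|E\widetilde G_{11}\|\lesssim n^{-1/4}$. For $s\in[0,1]$, the resolvent of $\widetilde Y-sE$ is
$$G_s=\widetilde G-s\widetilde GP(1+sE\widetilde G_{11})^{-1}E\widetilde G.$$
Consequently,
$$\|\Omega(G_s-\widetilde G)\Omega\|_2\le2\|\Omega\widetilde GP\|_2\,\|E\|\,\|P_b\widetilde G\Omega\|_2\lesssim n^{1/2}.$$
So no eigenvalue crosses $\Gamma$ as $s$ goes from $0$ to $1$, and $Y^\tau$ is regular. ∎

## Appendix A. Ginibre computations

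Throughout, $Y=\mathsf G\Sigma^{1/2}$. Its rows are i.i.d. Gaussian with covariance $\Sigma/n$.

### A.1. Proof of Proposition 3.1

**Step 1: An exact formula.** For $0\le j<n$, let $R_j$ be the distance from row $j+1$ to the span of the first $j$ rows. Let $\xi_j$ be $R_j$ times an independent uniform phase.

Conjugating $Y$ by an independent Haar unitary gives a bi-unitarily invariant density $f$. It changes neither the eigenvalues nor the law of $(R_j)$. Put $\hat f(\lambda)=\int f(\operatorname{diag}\lambda+N)\,dN$, with $N$ strictly lower triangular. This function depends only on the moduli $|\lambda_j|$.

By the Schur decomposition, the randomly ordered eigenvalues have density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^2\hat f(\lambda)$; in particular, $\hat f$ is symmetric. By the LQ decomposition, $(\xi_j)$ has density proportional to $\prod_j|\xi_j|^{2(n-1-j)}\hat f(\xi)$. Expanding the Vandermonde determinants gives, for every bounded symmetric $H$,
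$$\mathbf EH(\lambda)=\sum_\pi\operatorname{sgn}\pi\ \mathbf E\Big[H(\xi)\prod_j\bar\xi_j^{\,j-\pi(j)}\Big].\tag{A.1}$$
The constant is fixed by taking $H=1$. In particular, the multisets $\{|\lambda_j|\}$ and $\{R_j\}$ have the same law.

**Step 2: The moduli.** Let $\mathcal F_j$ be generated by the first $j$ rows, let $Q_j$ project onto their span, and let $\Delta_j$ be the compression of $\Delta$ to the orthogonal complement. Given $\mathcal F_j$, the variable $Z_j=nR_j^2$ is a sum of independent exponentials whose means are the eigenvalues of $1+\Delta_j$. Tilting by $e^{\ell Z_j}$, with $\ell=\delta/(1+\delta)$, gives
$$\mathbf P(R_j>r\mid\mathcal F_j)=\frac{(1+\delta)^{n-j}e^{-\ell nr^2}}{\det(1-\delta\Delta_j)}\ \widetilde{\mathbf E}\big[e^{-\ell(Z_j-nr^2)};\,Z_j>nr^2\big].\tag{A.2}$$
For fixed $x$ we have $(1+\delta)^ne^{-\ell nr(x)^2}=e^{-\gamma/2-x+o(1)}$. Also $e^{-\gamma/2}/\sqrt{2\pi\gamma}=(1+o(1))\delta$.

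For $j\le n/2$, the tilted variance is of order $n$, and the Berry–Esseen error is $O(n^{-3/2}(n+\delta^{-3}))=O(\gamma^{-3/2})$. So the last factor in (A.2) is $O(\gamma^{-1/2})$. For $j>n/2$ we bound it by $1$. Since $\operatorname{Tr}\Delta_j\le\operatorname{Tr}\Delta+jn^{-1/3}$, we obtain the deterministic bound
$$\mathbf P(R_j>r\mid\mathcal F_j)\le C\delta e^{-j\delta/2}e^{-\ell n(r^2-r(0)^2)}\qquad(r\ge1,\ 0\le j<n).\tag{A.3}$$
This argument also works with $1/50$ in place of $1/100$ in the definition of admissibility.

Now let $j\le C'/\delta$, with $C'$ fixed. W.h.p. the Gram matrix of the first $C'/\delta$ rows is at least $1/2$. Hence $\operatorname{Tr}Q_j|\Delta|\le2\sum_{i\le C'/\delta}y_i|\Delta|y_i^*$, where $y_i$ are the rows. Each summand has mean $n^{-1}\operatorname{Tr}\Sigma|\Delta|=O(\gamma^{-1/2})$. So $\delta\operatorname{Tr}Q_j|\Delta|\to0$ in probability, uniformly in these $j$.

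By Jacobi's identity, $\det(1-\delta\Delta_j)/\det(1-\delta\Delta)$ is the determinant of the compression of $(1-\delta\Delta)^{-1}$ to the range of $Q_j$. It therefore tends to $1$. Moreover, the tilted mean is $nr(x)^2+O(1/\delta)=nr(x)^2+o(\sqrt n)$, and the tilted variance is $(1+o(1))n$. By Berry–Esseen, the last factor in (A.2) is $(1+o(1))/\sqrt{2\pi\gamma}$. Together with (A.3), this gives
$$\sum_j\mathbf P(R_j>r(x)\mid\mathcal F_j)\to\mathfrak ae^{-x}\quad\text{in probability}.$$

Let $\psi\ge0$ be a step function of the rescaled radius, with support bounded below. By (A.3), the successive products of $e^{-\psi(R_j)}/\mathbf E[e^{-\psi(R_j)}\mid\mathcal F_j]$ form a bounded martingale with mean one. It follows that the rescaled moduli converge to a Poisson process of intensity $\mathfrak ae^{-x}dx$. By (A.3), their factorial moments converge as well.

**Step 3: The angles.** Let $\psi_i(\lambda)=\mathbf 1_{r(x_i)<|\lambda|\le r(x_i')}\,e^{\mathrm i m_i\arg\lambda}$, with $x_i'$ finite and $m_i\in\mathbb Z$. Apply (A.1) to
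$$H=\sum_{j_1,\dots,j_k\text{ distinct}}\ \prod_i\psi_i(\lambda_{j_i}).$$
Integrating over the phases forces $\pi$ to fix all other indices and to satisfy $j_i-\pi(j_i)=m_i$.

The identity permutation contributes only if all $m_i=0$, and then gives the factorial moment of the moduli. Any other permutation forces two of the $j_i$ to lie within a bounded distance of each other. By (A.3), these terms total $O(\delta)$.

Thus the angular Fourier coefficients of all factorial moment measures converge to those of the Poisson process. This proves (i), with (A.3) covering unbounded rectangles.

**Step 4: The resolvent.** Let $u$ be complex Gaussian with covariance $1/n$, and let $v$ be uniform on the unit sphere, both independent of each other and of $Y$. Put $t^2=1/(100\delta)$ and $f(z)=t\,v^*G(z)u$. Then
$$\det(z-Y-tuv^*)=(1-f(z))\det(z-Y).$$
The phase of $f(z)$ is uniform given $Y$, so $\mathbf E\log|1-f|=\mathbf E\log_+|f|$. Jensen's formula therefore gives
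$$\frac1{2\pi}\int_0^{2\pi}\mathbf E\log_+|f(re^{i\theta})|\,d\theta\le\mathbf E\sum_j\log_+\frac{|\lambda_j(Y+tuv^*)|}{r}.$$
Given $v$, the matrix $Y+tuv^*$ has row covariance $(\Sigma+t^2vv^*)/n$, so (A.3) applies to it. Integrating in $r$,
$$\mathbf E\int_{|z|\ge r(x_0-1)}\log_+|f|\,d^2z\le C(n\delta)^{-2}.$$

Put $d=\gamma^{-1/8}/(n\delta)$. By (i) along subsequences, (A.3) and rotation invariance, w.h.p. no eigenvalue of $Y$ lies within distance $d$ of $\Gamma$. Then $\log_+|f|$ is subharmonic on the discs of radius $d$ centred on $\Gamma$. Markov's inequality and the sub-mean property give $\sup_\Gamma\log_+|f|\le\gamma^{1/2}$ w.h.p.

Finally, apply the reverse form of (1.3) at a point of $\Gamma$ that maximizes $\|G\|_2$. This gives $\sup_\Gamma\|G\|_2\prec n/t\prec n^{3/4}$. ∎

### A.2. Proof of Proposition 3.2

**Step 1: Preliminaries.** Put $\eta=n^{-1/2+\epsilon}$ and $I(\nu)=\nu-1-\log\nu$. Convexity in $\log\nu$ gives
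$$e^{-\frac n2I(\nu)}\le Ce^{-\gamma/4}\big(\nu/(1+\delta)\big)^{-n\delta/2}.\tag{A.4}$$

Let $V$ be a uniformly distributed orthonormal $p$-frame, with $p\in\{1,2\}$, and let $S=V^T\Sigma V$. W.o.p. $\|S-1\|\le\eta$ and $\|\Sigma V\|^2\le n^\epsilon$. For a uniform unit vector $v$, Jensen's inequality in the length of a Gaussian vector gives $\mathbf Ee^{n\delta v^T\Delta v}\le\det(1-2\delta\Delta)^{-1/2}\le C$. Hence
$$\mathbf E\exp\big(\tfrac{n\delta}2\operatorname{Tr}(S-1)\big)\le C.\tag{A.5}$$

If $M$ is deterministic and $Y'$ has i.i.d. centred Gaussian rows with covariance $\Theta/n$, then
$$\mathbf E|\det(M+Y')|^2=\int_0^\infty ne^{-ns}\det(M^*M+s\Theta)\,ds.\tag{A.6}$$
To see this, write $Y'=\mathsf G\Theta^{1/2}$ and expand in the minors of $\mathsf G$. They are orthogonal, and those of size $k$ have second moment $k!/n^k$. The Cauchy–Binet formula then gives (A.6).

For $|z|\ge r(x_0-1)$ we have $\operatorname{Tr}\Sigma\le n|z|^2(1-\delta/2)$. So any nonnegative $\Theta$ of size $n-p$ with $\operatorname{Tr}\Theta\le\operatorname{Tr}\Sigma$ satisfies
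$$\int_0^\infty ne^{-ns}s^k\det(|z|^2+s\Theta)\,ds\le C|z|^{2(n-p)}\delta^{-1}(n\delta)^{-k},\qquad k\le2.\tag{A.7}$$

**Step 2: No eigenvalue in $\mathcal A$.** We use the Kac–Rice formula for invariant subspaces, that is, the Jacobian of the partial real Schur decomposition [EKS, E]. The expected number of $p$-dimensional invariant subspaces on which $Y$ acts by a matrix $B$ in a conjugation-invariant set is
$$\operatorname{Vol}\mathrm{Gr}(p,n)\int dB\ \mathbf E_V\Big[\Big(\frac n{2\pi}\Big)^{np/2}(\det S)^{-n/2}e^{-\frac n2\operatorname{Tr}BS^{-1}B^T}\ \mathbf E\prod_{\lambda\in\operatorname{spec}B}|\det(\lambda-Y')|\Big].$$
Here $Y'$ is the compression of $Y$ to $V^\perp$, conditioned on $YV=VB$. Its rows are i.i.d. and centred, and their covariance is $1/n$ times the Schur complement of $S$ in $\Sigma$. By Stirling's formula, $\operatorname{Vol}\mathrm{Gr}(p,n)\,(n/2\pi)^{np/2}\le Cn^{p(p+1)/4}e^{np/2}$.

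For $p=1$, use the Cauchy–Schwarz inequality and (A.4)–(A.7). The expected number of real eigenvalues in $\mathcal A$ is at most
$$C\sqrt{n/\delta}\int_{r(x_0-1)}^\infty\mathbf E\,e^{-\frac n2I(x^2/S)}\frac{dx}x\le C\sqrt{n/\delta}\ \frac{e^{-\gamma/4}}{n\delta}=O(\gamma^{-1/4}).$$

For $p=2$, let $\nu_1,\nu_2$ be the eigenvalues of $BS^{-1}B^T$. The expected number of nonreal pairs in $\mathcal A$ is at most
$$Cn^{3/2}\delta^{-1}\int\mathbf E_V\,e^{-\frac n2(I(\nu_1)+I(\nu_2))}\,dB.$$
Up to an error $O(n^{-D})$, we may restrict to $\|S-1\|\le\eta$ and $|\nu_i-1|\le\eta$. Then $B$ is within $C\eta$ of a rotation whose angle is within $C\alpha$ of $0$ or $\pi$. Such matrices have volume $O(\alpha\eta^3)$. By (A.4) and (A.5), the integrand is $O(e^{-\gamma/2})$. The total is $O(\alpha n^{4\epsilon})=o(1)$.

**Step 3: The law of a resolvent vector.** Fix $z=x+iy$ with $r(x_0-1)\le|z|\le4$. Let $U$ be an independent real Gaussian $n\times2$ matrix with entries of variance $1/n$. Put $w=G(z)U(1,i)^T$ and $W=[\operatorname{Re}w,\operatorname{Im}w]$. Then
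$$WZ-YW=U,\qquad Z=\begin{pmatrix}x&y\\-y&x\end{pmatrix}.$$
By a linear change of variables, $W$ has density
$$(n/2\pi)^n\,\mathbf E\big[|\det(z-Y)|^2e^{-\frac n2\|WZ-YW\|_2^2}\big].$$

Write $W=VA^{-1/2}$, where $A=(W^TW)^{-1}$ has eigenvalues $a_-\le a_+$. Put
$$B=A^{-1/2}ZA^{1/2},\qquad N=B(S+A)^{-1}.$$
The Jacobian of the polar decomposition and a Gaussian integration give the law of $(A,V)$:
$$c_n(\det A)^{-3/2}\det(S+A)^{-n/2}e^{-\frac n2\operatorname{Tr}B(S+A)^{-1}B^T}\,\mathcal D\ dA\,dV,\qquad c_n\le Cn^{3/2}e^n.$$
Here $dV$ is the uniform probability measure, and $\mathcal D$ is the mean of $|\det(z-Y)|^2$ under the Gaussian tilt. It is given by (A.6) with
$$M=z-VNV^T\Sigma,\qquad \Theta=\Sigma-\Sigma V(S+A)^{-1}V^T\Sigma.$$

Apply Fischer's inequality to $M^*M+s\Theta$, with blocks $V$ and $V^\perp$. The $V^\perp$ block is at most $|z|^2+s\Sigma_\perp$ plus a nonnegative matrix of rank at most two and norm at most $\|N\|^2\|\Sigma V\|^2$. Here $\Sigma_\perp$ is the compression of $\Sigma$. For the $V$ block, note that
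$$V^T\Theta V\le A,\qquad MVA^{-1/2}=V\big(A^{-1/2}(z-Z)+NA^{1/2}\big).$$
The matrix $z-Z$ is normal, with eigenvalues $0$ and $2iy$. By Hadamard's inequality in its eigenbasis, the determinant of the $V$ block is at most
$$C\det A\,\big(\|N\|^2a_++s\big)\big(y^2/a_-+\|N\|^2a_++s\big).$$

Now let $\nu_1,\nu_2$ be the eigenvalues of $B(S+A)^{-1}B^T$, so that $\nu_1\nu_2=|z|^4/\det(S+A)$. Use (A.7), and note that $dA$ contributes the factor $a_+-a_-$. The density of $(a_-,a_+)$ is then at most
$$Cn^2\frac{a_+-a_-}{\sqrt{a_-a_+}}\ \mathbf E_V\Big[(1+\|N\|^2\|\Sigma V\|^2)^2(\|N\|^2a_++\eta)\Big(\frac{y^2}{a_-}+\|N\|^2a_++\eta\Big)e^{-\frac n2(I(\nu_1)+I(\nu_2))}\Big].\tag{A.8}$$
In an oriented eigenbasis of $A$,
$$B=\begin{pmatrix}x&yk\\-y/k&x\end{pmatrix},\qquad k=\sqrt{a_+/a_-}.$$

**Step 4: Integration.** Let $L\ge n^{1/4+\epsilon}$. The event $\|w\|\ge L$ implies $a_-\le2/L^2$.

We may restrict (A.8) to the set where $\|S-1\|\le\eta$, $\|\Sigma V\|^2\le n^\epsilon$ and $|\nu_i-1|\le\eta$, at a cost $O(n^{-D}/L)$. Indeed, $y^2/a_-\le\|B\|^2/a_+$, and both $a_+$ and $\|B\|$ are bounded by polynomials in $n$ and the $\nu_i^{\pm1}$. The integrand is therefore at most
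$$n^C(a_-a_+)^{-1/2}(1+a_+)^{-2}e^{-\frac n4(I(\nu_1)+I(\nu_2))}.$$

On the restricted set, consider $\zeta=A^{-1/2}(1,i)^T$. It satisfies $B\zeta=z\zeta$, $\zeta^*A\zeta=2$ and $\|\zeta\|=\|w\|$. Thus
$$\max_i\nu_i\ge\frac{|z|^2\|\zeta\|^2}{\zeta^*S\zeta+2},$$
which gives $|z|\le1+C\eta$. The formula for $\nu_1\nu_2$ then gives $a_+\le C\eta$. Hence $B^TB=1+O(\eta)$. The difference of the singular values of $B$ is $|y|(k-1/k)$, so this quantity is $O(\eta)$. We distinguish two cases, with $C_1$ a large constant.

If $|y|\le C_1\eta$, then $y^2/a_-\le C\eta^2/a_+$. Integrating (A.8) gives
$$\mathbf P(\|w\|\ge L)\le Cn^{2+2\epsilon}\eta^{7/2}/L\le n^{1/4+6\epsilon}/L.$$

If $|y|>C_1\eta$, then $k\le2$ and $a_+-a_-\le Ca_-\eta/|y|$. In particular $n\delta a_+=o(1)$. By (A.4) and (A.5), the exponential factor has mean $O(e^{-\gamma/2})$. Therefore
$$\mathbf P(\|w\|\ge L)\le Cn^{2+2\epsilon}\eta^3e^{-\gamma/2}L^{-2}+n^{-D}/L\le n^{6\epsilon}L^{-2}+n^{-D}/L.$$

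The two cases occupy areas $O(\eta^2)$ and $O(\eta)$ in the $z$-plane. For $|z|>1+C\eta$, only the error $n^{-D}/L$ remains. Integrating these tails against $dL/L$, we obtain, with $L_0=n^{1/4+10\epsilon}$,
$$\mathbf E\int_{r(x_0-1)\le|z|\le4}\log_+\frac{\|w(z)\|}{L_0}\,d^2z\le n^{-1-\epsilon}.$$

The discs of radius $1/(4n\delta)$ centred in $\mathcal A'$ lie in $\mathcal A$. By Step 2, w.h.p. $\log_+(\|w\|/L_0)$ is subharmonic on all of them. Their area is of order $1/(n\gamma)$, so the sub-mean property gives $\sup_{\mathcal A'}\|w\|\le2L_0$ w.h.p. The reverse form of (1.3), at a point maximizing $\|G\|_2$, yields $\sup_{\mathcal A'}\|G\|_2\prec n^{3/4}$. ∎
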